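\documentclass[a4paper,11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Norm}{\mathrm{N}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}

\title{\sffamily\bfseries Gaussian primes in narrow sectors and a sixth moment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Gaussian primes of norm at most $X$ are known to equidistribute in all sectors of angle $X^{-3/10 + \epsilon}$ and in almost all sectors of angle $X^{-3/5 + \epsilon}$. We improve these exponents to $1/3$ and $2/3$ by bounding the sixth moment of the Hecke $L$-functions of $\Q(i)$ in the angular aspect.
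\end{abstract}

\section{Introduction}
A non-zero ideal $\nn$ of $\Z[i]$ has an angle $\theta_\nn \in \R/\frac{\pi}{2}\Z$, namely the argument of any generator. Hecke \cite{Hecke} proved that the angles of the prime ideals are equidistributed. For this purpose he introduced the characters $\lambda^k(\nn) := e^{4ik\theta_\nn}$ and their $L$-functions $L(s, \lambda^k)$. If we write
\[
\Pi(X, \beta, \delta) := |\{\mathfrak{p} \text{ prime} : \Norm\mathfrak{p} \leq X, \ \theta_{\mathfrak{p}} \in [\beta, \beta + \delta)\}|,
\]
then his theorem says that for fixed $\beta$ and $\delta$
\begin{align}
\label{eHecke}
\Pi(X, \beta, \delta) \sim \frac{2\delta}{\pi} \li(X).
\end{align}
Beginning with Kubilius, many authors have asked how fast $\delta$ may shrink with $X$. Under GRH, (\ref{eHecke}) holds for all $\beta$ if $\delta \geq X^{-1/2 + \epsilon}$. Parzanchevski and Sarnak \cite{PS} and Rudnick and Waxman \cite{RW} showed, also under GRH, that it holds for almost all $\beta$ if $\delta \geq X^{-1 + \epsilon}$.

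The unconditional results are much weaker. In 1976, Ricci \cite{Ricci} proved a zero density estimate with exponent $10/3$ for the functions $L(s, \lambda^k)$, and deduced (\ref{eHecke}) for all $\beta$ and $\delta \geq X^{-3/10 + \epsilon}$. Huang, Liu and Rudnick \cite{HLR} obtained (\ref{eHecke}) for almost all $\beta$ and $\delta \geq X^{-3/5 + \epsilon}$. These are the best ranges for an asymptotic formula that we are aware of. Harman and Lewis \cite{HL} gave a lower bound for $\delta \geq X^{-0.381}$, and J\"arviniemi and Ter\"av\"ainen \cite{JT} found products of two primes in almost all sectors of far smaller angle.

As explained in \cite{JT}, a major obstacle is our poor understanding of the moments of $L(\frac{1}{2}, \lambda^k)$ with $k \leq K$. The second moment is $\ll K^{1 + \epsilon}$. Together with the Weyl bound $L(\frac{1}{2}, \lambda^k) \ll k^{1/3 + \epsilon}$, see \cite{Sohne}, this gives $K^{5/3 + \epsilon}$ for the fourth moment and $K^{7/3 + \epsilon}$ for the sixth moment. In this paper we lower these exponents to $3/2$ and $2$. This gives us control over longer sums of type I in Vinogradov's method, and leads to the following two results.

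\begin{theorem}
\label{tAll}
Let $\epsilon > 0$ and $X^{-1/3 + \epsilon} \leq \delta \leq \frac{\pi}{2}$. Then we have uniformly in $\beta$
\[
\Pi(X, \beta, \delta) = \frac{2\delta}{\pi} \li(X) + O_\epsilon\left(\frac{\delta X}{\exp\left((\log X)^{0.05}\right)}\right).
\]
\end{theorem}

\begin{theorem}
\label{tAlmost}
Let $\epsilon > 0$ and $X^{-2/3 + \epsilon} \leq \delta \leq \frac{\pi}{2}$. Then
\[
\int_0^{\pi/2} \left|\Pi(X, \beta, \delta) - \frac{2\delta}{\pi} \li(X)\right|^2 d\beta \ll_\epsilon \frac{(\delta X)^2}{\exp\left((\log X)^{0.05}\right)}.
\]
\end{theorem}

Both are consequences of our bound for the sixth moment.

\begin{theorem}
\label{tSixth}
For every $\epsilon > 0$ there is $B > 0$ such that for all $K \geq 2$ and $t \in \R$
\[
\sum_{1 \leq k \leq K} \left|L\left(\tfrac{1}{2} + it, \lambda^k\right)\right|^6 \ll_\epsilon K^{2 + \epsilon} (1 + |t|)^B.
\]
\end{theorem}

We also improve the exponent in Ricci's density estimate from $10/3$ to $3$. Let $N(\sigma, K, T)$ be the number of zeros $\varrho$ of $\prod_{1 \leq k \leq K} L(s, \lambda^k)$ with $\re \varrho \geq \sigma$ and $|\im \varrho| \leq T$.

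\begin{theorem}
\label{tZeros}
For every $\epsilon > 0$ there is $B > 0$ such that for all $K, T \geq 2$ and $\frac{1}{2} \leq \sigma \leq 1$
\[
N(\sigma, K, T) \ll_\epsilon K^{(3 + \epsilon)(1 - \sigma)} (T \log K)^B.
\]
\end{theorem}

Theorem \ref{tSixth} is the angular analogue of Heath-Brown's bound for the twelfth moment of $\zeta(s)$ \cite{HB1} and of Jutila's bound for the sixth moment of a cusp form $L$-function in the $t$-aspect \cite{Jutila1}. The plan of summing mean squares over many short intervals is due to Heath-Brown, and its combination with spectral theory goes back to Iwaniec \cite{Iwaniec1}. For related uses of Poincar\'e series, see Good \cite{Good} and Reznikov \cite{Reznikov}. Here a short mean square is a sum over pairs $(v, v')$ of Gaussian integers with nearly the same argument. We group the pairs according to the lattice they span. This turns the sum into a single Poincar\'e series, evaluated at well-spaced points of the modular surface.

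We do not reach the ranges predicted by GRH. Any further progress by our method would seem to require a better bound than $K^{3/2}$ for the fourth moment of partial sums of length $K^{3/4}$.

\section{Preliminaries}
Throughout, $0 < \epsilon < \frac{1}{100}$. The letter $B$ stands for a constant depending only on $\epsilon$, which may change from line to line. Implied constants may depend on $\epsilon$ and on the implied constants in the hypotheses, and $K$ and $X$ are large in terms of these. We fix a smooth function $\psi: (0, \infty) \rightarrow [0, 1]$, supported in $[\frac{1}{2}, 2]$, with $\sum_{j \in \Z} \psi(x/2^j) = 1$. Inserting this identity in a sum will be called splitting dyadically.

\subsection{Hecke characters}
Call an ideal primitive if it is not divisible by a rational integer greater than $1$. Two non-parallel Gaussian integers have determinant at least $1$ in absolute value. Hence the angles of the primitive ideals of norm at most $N$ are spaced $\gg 1/N$ apart.

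\begin{lemma}
\label{lMean}
Let $N \geq 2$ and suppose that $|a_\nn| \leq \tau(\nn)^m$, where $\tau$ is the divisor function. Then
\[
\sum_{|k| \leq K} \left|\sum_{\Norm\nn \leq N} a_\nn \lambda^k(\nn)\right|^2 \ll_m (K + N) N (\log N)^{O_m(1)}.
\]
\end{lemma}

\begin{proof}
Write $\nn = d\mm$ with $d \geq 1$ and $\mm$ primitive. By the classical large sieve, the left hand side is
\[
\ll (K + N) \sum_{\mm} \left|\sum_{d^2 \Norm\mm \leq N} a_{d\mm}\right|^2 \ll (K + N) (\log N)^{O_m(1)} \sum_{\Norm\mm \leq N} \tau(\mm)^{2m} \frac{N}{\Norm\mm}. \qedhere
\]
\end{proof}

\begin{lemma}
\label{lPointwise}
If $2 \leq N \leq N' \leq 2N$ and $0 < |k| \leq \exp\left((\log N)^{10/9}\right)$, then
\[
\sum_{N < \Norm\nn \leq N'} \frac{\Lambda(\nn) \lambda^k(\nn)}{\Norm\nn} \ll \exp\left(-(\log N)^{0.1}\right).
\]
\end{lemma}

\begin{proof}
This is the pointwise bound in Section 3.1 of \cite{JT}. It rests on the zero-free region of Coleman \cite{Coleman}.
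\end{proof}

For $k \geq 1$, the function $\pi^{-s} \Gamma(s + 2k) L(s, \lambda^k)$ is entire and invariant under $s \mapsto 1 - s$. We use this in the following form.

\begin{lemma}
\label{lAFE}
Let $K \leq k \leq 2K$, $|t| \leq K^\epsilon$ and $c := 1/\log K$. Then
\[
L\left(\tfrac{1}{2} + it, \lambda^k\right) \ll 1 + \log K \sum_N \int_{-\log K}^{\log K} \left|\sum_\nn \frac{\lambda^k(\nn) \psi(\Norm\nn/N)}{\Norm\nn^{\frac{1}{2} + c + i(t + u)}}\right| du,
\]
where $N$ runs over the powers of $2$ with $1 \leq N \leq K^{1 + \epsilon}$.
\end{lemma}

\begin{proof}
Put $s := \frac{1}{2} + it$. By Theorem 5.3 of \cite{IK}, $|L(s, \lambda^k)|$ is at most twice the absolute value of
\[
\sum_\nn \frac{\lambda^k(\nn)}{\Norm\nn^s} \cdot \frac{1}{2\pi i} \int_{(3)} \frac{\Gamma(s + z + 2k)}{\Gamma(s + 2k)} (\pi \Norm\nn)^{-z} e^{z^2} \frac{dz}{z}.
\]
For bounded $\re z > 0$, the quotient of gamma functions is $\ll K^{\re z} e^{O(|z|)}$ by Stirling's formula. Split the sum dyadically. If $N > K^{1 + \epsilon}$, we move the contour far to the right. Otherwise we move it to $\re z = c$ and truncate at $|\im z| = \log K$.
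\end{proof}

\subsection{The modular surface}
We equip the upper half plane $\HH$ with the measure $d\mu = y^{-2} \, dx \, dy$ and the Laplacian $\Delta = y^2(\partial_x^2 + \partial_y^2)$. Let $\mathcal{M} := \mathrm{PSL}_2(\Z) \backslash \HH$ and let $\|\cdot\|$ be the norm of $L^2(\mathcal{M})$. We refer to \cite{Iwaniec2} for the following facts. The cuspidal subspace has an orthonormal basis of Hecke--Maass forms
\[
u_j(z) = \sqrt{y} \sum_{n \neq 0} \rho_j(n) K_{it_j}(2\pi |n| y) e(nx),
\]
where $t_j > 1$ and $\rho_j(-n) = \pm \rho_j(n)$ with a sign depending only on $j$. The Eisenstein series $E_t(z) := E(z, \frac{1}{2} + it)$ has the constant term $y^{\frac{1}{2} + it} + \varphi(t) y^{\frac{1}{2} - it}$ with $|\varphi(t)| = 1$. Its other terms have the same shape as above, with coefficients
\[
\rho(t, n) \ll \frac{\tau(|n|) \sqrt{\cosh \pi t}}{|\zeta(1 + 2it)|}.
\]
For smooth and compactly supported $F$ on $\mathcal{M}$ we have
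\begin{align}
\label{eParseval}
\|F\|^2 = \frac{3}{\pi} |\langle F, 1 \rangle|^2 + \sum_j |\langle F, u_j \rangle|^2 + \frac{1}{4\pi} \int_\R |\langle F, E_t \rangle|^2 dt.
\end{align}

\begin{lemma}
\label{lSpectral}
For all $m, N \geq 1$ and all complex numbers $a_n$ we have
\[
\sum_{m \leq t_j \leq m + 1} \frac{1}{\cosh \pi t_j} \left|\sum_{0 < |n| \leq N} a_n \rho_j(n)\right|^2 \ll (m + N)^{1 + \epsilon} \sum_n |a_n|^2.
\]
\end{lemma}

\begin{proof}
Apply Theorem 1.1 of Jutila \cite{Jutila2} to the positive and the negative $n$ separately.
\end{proof}

Let $v, v' \in \Z[i]$ with $\im(v\overline{v'}) > 0$. They span a sublattice $\LL$ of $\Z[i]$ of index $\im(v\overline{v'})$, and $\mathrm{SL}_2(\Z)$ acts simply transitively on such bases of $\LL$. So the image $z_\LL$ of $v/v'$ in $\mathcal{M}$ depends only on $\LL$. The next lemma is a large sieve inequality for these points, in the spirit of Chamizo \cite{Chamizo}.

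\begin{lemma}
\label{lPoints}
Let $F$ be smooth and compactly supported on $\mathcal{M}$, and let $W, T \geq 1$. Then
\[
\sum_{[\Z[i] : \LL] \leq W} |F(z_\LL)| \ll W (\log 2W) (T + W) \left(\|F\| + T^{-2} \|\Delta F\|\right).
\]
\end{lemma}

\begin{proof}
Call $\LL$ reduced if it generates the unit ideal. Every lattice is of the form $c\LL$ with $c \in \Z[i]$ and $\LL$ reduced, and $z_{c\LL} = z_\LL$. There are $\ll W^2/|c|^4$ lattices of index at most $W/|c|^2$. We apply the Cauchy--Schwarz inequality for each $c$, and see that it suffices to prove
\begin{align}
\label{eReduced}
\sum_{\substack{[\Z[i] : \LL] \leq W \\ \LL \text{ reduced}}} |F(z_\LL)|^2 \ll (T^2 + W^2) \left(\|F\|^2 + T^{-4} \|\Delta F\|^2\right).
\end{align}
Let $\mathcal{B}(z)$ be the hyperbolic disc of radius $1/T$ around $z \in \HH$. The interior estimate for the Laplacian on a disc gives, after rescaling,
\[
|F(z)|^2 \ll T^2 \int_{\mathcal{B}(z)} \left(|F|^2 + T^{-4} |\Delta F|^2\right) d\mu.
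\]
We sum this over the points $z_\LL$ and fold the integrals to $\mathcal{M}$. Then (\ref{eReduced}) follows if, for every $z \in \HH$, there are $\ll 1 + W^2/T^2$ coprime pairs $(v, v')$ with $0 < \im(v\overline{v'}) \leq W$ and $v/v' \in \mathcal{B}(z)$.

A given quotient comes from at most four coprime pairs. If $z_1 = v_1/v_1'$ and $z_2 = v_2/v_2'$ are distinct quotients, their hyperbolic distance $d$ satisfies
\[
2(\cosh d - 1) = \frac{|z_1 - z_2|^2}{\im z_1 \im z_2} = \frac{|v_1v_2' - v_2v_1'|^2}{\im(v_1\overline{v_1'}) \im(v_2\overline{v_2'})} \geq \frac{1}{W^2}.
\]
Hence $d \gg 1/W$, and comparing areas gives the required bound.
\end{proof}

\section{The sieve}
\label{sSieve}
By a \emph{block} of length $N \geq 1$ we mean a sum
\[
A(k, t) := \sum_{N/2 \leq \Norm\nn \leq 2N} a_\nn \lambda^k(\nn) \Norm\nn^{it}, \quad |a_\nn| \leq 1.
\]
We say that $A$ is of type I if $N > K^{3/4}$ and $a_\nn = w(\Norm\nn/N)$, where $w$ is smooth, supported in $[\frac{1}{2}, 2]$ and satisfies $w^{(j)} \ll_j 1$. We say that $A$ is of type II if $N \leq K^{3/4}$, with no further condition on the coefficients. Take a constant $B_0$ that is sufficiently large in terms of $\epsilon$, and put
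\[
A^\ast(k) := \sup_{t \in \R} \frac{|A(k, t)|}{(1 + |t|)^{B_0}}.
\]
Proposition \ref{pSumI} and Proposition \ref{pSumII} will show that a block of either type and of length $N \geq K^\epsilon$ satisfies
\begin{align}
\label{eLarge}
|\{1 \leq k \leq K : A^\ast(k) \geq N^{1 - \eta}\}| \ll K^{(3 + \epsilon)\eta} (\log K)^B
\end{align}
for all $\eta \geq 0$. In this section we deduce Theorems \ref{tAll}, \ref{tAlmost} and \ref{tZeros} from (\ref{eLarge}). We start by passing to products.

\begin{lemma}
\label{lProduct}
Let $A_1, \ldots, A_r$ be blocks of type I or II with $r \leq 10$. Suppose that the product $M$ of their lengths $N_1, \ldots, N_r$ is at least $K^{1/3}$. Then we have for $0 < \xi \leq 1$
\[
|\{1 \leq k \leq K : A_1^\ast(k) \cdots A_r^\ast(k) \geq \xi M\}| \ll \xi^{-(3 + \epsilon) \frac{\log K}{\log M}} (\log K)^B.
\]
\end{lemma}

\begin{proof}
Put $\epsilon_1 := \epsilon/200$. Let $J$ be the set of $j$ with $N_j \geq K^{\epsilon_1}$, so that $M' := \prod_{j \in J} N_j \geq M^{1 - 30\epsilon_1}$. There is an absolute constant $C \geq 1$ with $A_j^\ast(k) \leq CN_j$ for all $j$ and $k$. Define $\eta \geq 0$ by $M'^{-\eta} = C^{-10}\xi$. For every $k$ that we are counting, there is $j \in J$ with $A_j^\ast(k) \geq N_j^{1 - \eta}$. Now use (\ref{eLarge}) with $\epsilon_1$ in place of $\epsilon$, and note that $(3 + \epsilon_1)/(1 - 30\epsilon_1) \leq 3 + \epsilon$.
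\end{proof}

\begin{prop}
\label{pPrimes}
Let $\nu \in \{1, 2\}$, $K := X^{\nu/3 - \epsilon}$ and $H := \exp\left((\log X)^{0.05}\right)$. Let $g$ be a smooth function, supported in $[X/H, 2X]$, with $x^j g^{(j)}(x) \ll_j H^j$ for all $j \geq 0$. Define
\[
P(k) := \sum_\nn \Lambda(\nn) g(\Norm\nn) \lambda^k(\nn).
\]
Then $\sum_{1 \leq k \leq K} |P(k)|^\nu \ll (X/H)^\nu$.
\end{prop}

\begin{proof}
Let $\mu_0$ be the M\"obius function of $\Z[i]$ restricted to ideals of norm at most $(2X)^{1/5}$. On ideals of norm at most $2X$ we have Heath-Brown's identity \cite{HB2}
\[
\Lambda = \sum_{j = 1}^5 (-1)^{j - 1} \binom{5}{j} \, \mu_0^{\ast j} \ast 1^{\ast (j - 1)} \ast \log \Norm.
\]
We insert this in $P(k)$ and split every variable dyadically. Only tuples of lengths with product $X/H \ll M \ll X$ contribute. By Mellin inversion, $g(x) = \int_\R \tilde{g}(t) x^{it} dt$ with
\[
\int_\R |\tilde{g}(t)| (1 + |t|)^{10B_0} dt \ll H^B.
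\]
After dividing the logarithm by $\log 8X$, we obtain
\[
|P(k)| \leq H^B \max A_1^\ast(k) \cdots A_r^\ast(k),
\]
where the maximum is over $\ll (\log X)^{10}$ tuples of blocks, independent of $k$. The blocks coming from $\mu_0$ have length at most $2(2X)^{1/5} \leq K^{3/4}$, and the others have smooth coefficients. So all of them are of type I or II. Since $(3 + \epsilon) \log K/\log M \leq \nu - \epsilon$, Lemma \ref{lProduct} shows that
\[
|\{1 \leq k \leq K : |P(k)| \geq \xi X\}| \ll H^B \xi^{-\nu + \epsilon}
\]
for $0 < \xi \leq 1$. On the other hand, Lemma \ref{lPointwise} and partial summation give $|P(k)| \leq \xi_0 X$ with $\xi_0 := \exp\left(-\frac{1}{2}(\log X)^{0.1}\right)$. Summing over $\xi = 2^{-j}\xi_0$ we get
\[
\sum_{1 \leq k \leq K} |P(k)|^\nu \ll X^\nu H^B \xi_0^\epsilon \ll (X/H)^\nu. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{tAll} and Theorem \ref{tAlmost}]
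Take $\nu = 1$ for the first theorem and $\nu = 2$ for the second. After renaming $\epsilon$ we have $\delta \geq X^{-\nu/3 + 2\epsilon}$. Let $K$ and $H$ be as in Proposition \ref{pPrimes}, so that $1/K \leq \delta/H$.

Choose functions $g^\pm$ as in that proposition with $\int (g^+ - g^-) \ll X/H$ and
\[
0 \leq g^-(x) \log x \leq \mathbf{1}_{[2X/H, X]}(x) \leq g^+(x) \log x \leq 1.
\]
Let $P^\pm(k)$ be the corresponding sums. The prime ideal theorem gives $P^\pm(0) = \li(X) + O(X/H)$. We also bound the indicator function of $[0, \delta)$ on $\R/\frac{\pi}{2}\Z$ from above and below by Selberg's polynomials $\sum_{|k| \leq K} c_k^\pm e^{4ik\theta}$, see \cite[Chapter 1]{Montgomery}. They satisfy $c_0^\pm = 2\delta/\pi + O(1/K)$ and $c_k^\pm \ll \delta$.

Primes of degree $1$ are primitive, so the sector contains $\ll \delta X/H$ of them with norm below $2X/H$. Let $E(\beta)$ be the number of prime powers of norm at most $2X$ in the sector that are not primes of degree $1$. Then
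\[
\Pi(X, \beta, \delta) - \frac{2\delta}{\pi} \li(X) \ll \frac{\delta X}{H} + E(\beta) + \sum_\pm \left|\sum_{0 < |k| \leq K} c_k^\pm e^{-4ik\beta} P^\pm(k)\right|.
\]
We have $E(\beta) \ll X^{1/2}$ and $\int E(\beta) d\beta \ll \delta X^{1/2}$, and hence $\int E(\beta)^2 d\beta \ll \delta X$. Furthermore, $|P^\pm(-k)| = |P^\pm(k)|$. Proposition \ref{pPrimes} now gives Theorem \ref{tAll} by the triangle inequality and Theorem \ref{tAlmost} by Parseval's identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tZeros}]
Each $L(s, \lambda^k)$ has $\ll T \log KT$ zeros in the region. So we may assume that $T \leq K$, and it is enough to count the $k$ for which there is such a zero $\varrho$.

Fix a smooth function $\omega: [0, \infty) \rightarrow [0, 1]$ that is $1$ on $[0, 1]$ and $0$ on $[2, \infty)$. We apply Mellin inversion to $\omega$ and move the contour to real part $-10$. Since $L(\varrho, \lambda^k) = 0$, there is no residue, and the functional equation gives
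\[
\sum_\nn \omega(\Norm\nn/K^3) \lambda^k(\nn) \Norm\nn^{-\varrho} \ll K^{-10}.
\]
Multiply by $\sum_{\Norm\mm \leq K^{1/2}} \mu(\mm) \lambda^k(\mm) \Norm\mm^{-\varrho}$. We get $\sum_\nn c_\nn \lambda^k(\nn) \Norm\nn^{-\varrho} \ll K^{-1}$, where $c_{(1)} = 1$ and $c_\nn = 0$ for $1 < \Norm\nn \leq K^{1/2}$. Hence there is a power of two $M_0 \geq K^{1/2}/2$ with
\[
\left|\sum_\nn c_\nn \psi(\Norm\nn/M_0) \lambda^k(\nn) \Norm\nn^{-\varrho}\right| \gg \frac{1}{\log K}.
\]
Open the convolution $c_\nn$, split both variables dyadically and apply Mellin inversion to $\psi(x) x^{-\varrho}$. It follows that
\[
A_1^\ast(k) A_2^\ast(k) \geq (T \log K)^{-B} M^\sigma
\]
for one of $\ll (\log K)^2$ pairs of blocks of type I or II, where $M \asymp M_0$ is the product of the two lengths. These pairs do not depend on $k$ or $\varrho$. We conclude by Lemma \ref{lProduct} with $\xi = (T \log K)^{-B} M^{\sigma - 1}$.
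\end{proof}

It remains to prove (\ref{eLarge}). In Section \ref{sPoincare} we bound the norm of a Poincar\'e series. Section \ref{sSumI} uses this bound to prove Theorem \ref{tSixth} and to treat the blocks of type I. The blocks of type II are easier, and are treated in Section \ref{sSumII}.

\section{A Poincar\'e series}
\label{sPoincare}
Put $Z := K^\epsilon$. In this section $G$ and $Y$ are real numbers with
\begin{align}
\label{eRange}
ZK^{1/2} \leq G \leq K/2, \quad Z^4/K \leq Y \leq 4/G,
\end{align}
and we set $T := KY \geq Z^4$. We call a smooth function $b$ on $\HH$ an \emph{amplitude} if it is supported in $\frac{1}{8} \leq x \leq 4$, $\frac{Y}{2} \leq y \leq 2Y$ and satisfies
\[
\partial_x^{j_1} (y\partial_y)^{j_2} b \ll_{j_1, j_2} Z^{2j_1 + 2j_2}
\]
for all $j_1, j_2 \geq 0$. Let $\RR$ be a non-empty set of integer multiples of $G$ in $[K/2, 2K]$. For an amplitude $b$ and complex numbers $c_\kappa \ll 1$ we define
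\[
D(\phi) := \sum_{\kappa \in \RR} c_\kappa e^{i\kappa\phi}, \quad f(z) := b(z) D(\arg z), \quad F(z) := \sum_{\gamma \in \mathrm{PSL}_2(\Z)} f(\gamma z).
\]
The function $D$ has period $2\pi/G$, and $\arg z \asymp Y \ll 1/G$ on the support of $b$. Integrating in polar coordinates we find
\begin{align}
\label{eNormf}
\int_\HH |f|^2 d\mu \ll \frac{|\RR|}{GY^2}.
\end{align}
The support of $f$ covers a typical point of $\mathcal{M}$ about $1/Y$ times. The next proposition shows that these sheets are essentially orthogonal.

\begin{prop}
\label{pPoincare}
We have
\[
\|F\|^2 + T^{-4} \|\Delta F\|^2 \ll Z^3 \frac{|\RR|}{GY^2}.
\]
\end{prop}

\begin{proof}
Since $\arg z$ is harmonic, we have
\[
\Delta f = (\Delta b) D(\arg z) + 2y^2 (\nabla b \cdot \nabla \arg z) D'(\arg z) + b \frac{y^2}{|z|^2} D''(\arg z).
\]
So $T^{-2} \Delta f = \sum_{j = 0}^2 b_j(z) K^{-j} D^{(j)}(\arg z)$ for certain amplitudes $b_j$. Each term has the same form as $f$, and therefore it is enough to bound $\|F\|$. Note that $|\RR|/(GY^2) \gg 1$, so errors of size $O(1)$ are harmless.

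Define $f_n(y) := \int_\R f(x + iy) e(-nx) dx$. Poisson summation gives
\[
F(z) = \sum_\gamma \sum_{n \in \Z} f_n(\im \gamma z) e(n \re \gamma z),
\]
where $\gamma$ now runs over the cosets of the group of translations. We have
\begin{align}
\label{eDerivatives}
\partial_x^{j_1} (y\partial_y)^{j_2} f \ll_{j_1, j_2} |\RR| \, T^{j_1 + j_2},
\end{align}
which implies $\sum_{|n| > ZT} |f_n(y)| \ll K^{-100}$. For any $z$ there are $\ll 1/Y \leq K$ cosets with $\im \gamma z \geq Y/2$, see Lemma 2.10 of \cite{Iwaniec2}. Hence we may remove the terms with $|n| > ZT$ from $F$, and we do so from now on. For the remaining $n$, (\ref{eRange}) shows that on the support of $f_n$
\[
\pi |n| y \leq 2\pi ZKY^2 \leq \frac{1}{2}.
\]
For $0 < |n| \leq ZT$ and integers $l \geq 0$ put
\[
M_{n, l}(t) := \int_0^\infty f_n(y) (\pi |n| y)^{2l + it} y^{-3/2} dy.
\]
Differentiating in $t$ inserts a factor $i\log(\pi |n| y) \ll \log K$. So Plancherel's theorem, first in $\log y$ and then in $x$, yields uniformly in $l$
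\begin{align}
\label{ePlancherel}
\sum_n \int_\R \left(|M_{n, l}(t)|^2 + |M_{n, l}'(t)|^2\right) dt \ll (\log K)^2 \int_\HH |f|^2 d\mu.
\end{align}
We claim that there is an absolute constant $c > 0$ such that, uniformly in $l$,
\begin{align}
\label{eNegligible}
M_{n, l}(t), \ M_{n, l}'(t) \ll K^{-100} (1 + |t|)^{-100} \quad \text{unless} \quad cT \leq |t| \leq ZT.
\end{align}
For $|t| > ZT$ this follows from (\ref{eDerivatives}) by partial integration in $\log y$. Now let $|t| < cT$, and fix $x$ and $\kappa$. As a function of $\log y$, the phase $\kappa \arg z + t \log y$ has derivative
\[
\kappa \frac{xy}{|z|^2} + t \gg T,
\]
provided that $c$ is small, and its higher derivatives are $\ll T$. Hence each partial integration saves a factor $Z^2/T \leq Z^{-2}$. In both cases the powers of $l$ that appear are absorbed by $(\pi |n| y)^{2l} \leq 4^{-l}$. This proves the claim. The same argument gives $\langle F, 1 \rangle = \int_\HH f \, d\mu \ll 1$.

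We now bound the cuspidal part of (\ref{eParseval}). For real $t \neq 0$ and $x > 0$ we have
\[
K_{it}(2x) = \frac{1}{2} \sum_\pm \sum_{l \geq 0} \frac{(-1)^l}{l!} \Gamma(\mp it - l) x^{2l \pm it}, \quad |\Gamma(\mp it - l)|^2 \leq |\Gamma(it)|^2 = \frac{\pi}{t \sinh \pi t}.
\]
We unfold $\langle F, u_j \rangle$, insert this series and apply the Cauchy--Schwarz inequality in $l$. This gives
\[
|\langle F, u_j \rangle|^2 \ll \sum_\pm \sum_{l \geq 0} \frac{1}{l!} \cdot \frac{1}{t_j \cosh \pi t_j} \left|\sum_n \overline{\rho_j(n)} M_{n, l}(\pm t_j)\right|^2.
\]
A smooth function $h$ satisfies $|h(t_j)|^2 \ll \int_m^{m + 1} (|h|^2 + |h'|^2)$ whenever $m \leq t_j \leq m + 1$. Combining this with Lemma \ref{lSpectral} we obtain
\[
\sum_j |\langle F, u_j \rangle|^2 \ll \sum_\pm \sum_{l \geq 0} \frac{1}{l!} \sum_{m \geq 1} \frac{(m + ZT)^{1 + \epsilon}}{m} \sum_n \int_m^{m + 1} \left(|M_{n, l}(\pm t)|^2 + |M_{n, l}'(\pm t)|^2\right) dt.
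\]
By (\ref{eNegligible}) we may restrict to $cT - 1 \leq m \leq ZT$, and there $(m + ZT)^{1 + \epsilon}/m \ll Z^2$. Then (\ref{ePlancherel}) and (\ref{eNormf}) give the required bound.

Finally, we turn to the Eisenstein series. Their constant terms contribute
\[
\ll \int_\R \left|\int_0^\infty f_0(y) y^{-3/2 + it} dy\right|^2 dt \ll \int_\HH |f|^2 d\mu.
\]
For the other terms we use the same series for $K_{it}$. For all real $t \neq 0$ we have
\[
|\rho(t, n) \Gamma(it)|^2 \ll \tau(|n|)^2 \, \frac{\log^2(2 + |t|)}{1 + |t|},
\]
because the pole of $\Gamma(it)$ at $t = 0$ is cancelled by that of $\zeta(1 + 2it)$. By the Cauchy--Schwarz inequality in $n$ and $l$, these terms contribute
\[
\ll ZT (\log K)^3 \sum_{l \geq 0} \frac{1}{l!} \sum_n \int_\R \frac{\log^2(2 + |t|)}{1 + |t|} |M_{n, l}(t)|^2 dt.
\]
This is again acceptable by (\ref{eNegligible}), (\ref{ePlancherel}) and (\ref{eNormf}).
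\end{proof}

\section{Sums of type I}
\label{sSumI}
We keep the notation $Z = K^\epsilon$. Let $1 \leq N \leq ZK$, and let $w$ be a smooth function, supported in $[\frac{1}{2}, 2]$, with $w^{(j)} \ll_j Z^j$ for all $j \geq 0$. For $k \in \Z$ we define
\[
S(k) := \sum_{v \in \Z[i]} w(|v|^2/N) e^{ik \arg v}.
\]
Then $S(4k) = 4\sum_\nn w(\Norm\nn/N) \lambda^k(\nn)$, while $S(k) = 0$ for $4 \nmid k$. Lemma \ref{lMean} gives
\begin{align}
\label{eSecond}
\sum_{K \leq k \leq 2K} |S(k)|^2 \ll Z^2 KN.
\end{align}

\begin{prop}
\label{pSixth}
We have
\[
\sum_{K \leq k \leq 2K} |S(k)|^6 \ll Z^{32} K^2 N^3.
\]
\end{prop}

\begin{proof}
By (\ref{eSecond}), the $k$ with $|S(k)|^2 \leq Z^8 K^{1/2} N$ contribute $\ll Z^{18} K^2 N^3$. Let $V \geq Z^8 K^{1/2}$ and let $\KK$ be the set of integers $k \in [K, 2K]$ with $|S(k)|^2 \geq VN$. If $\KK$ is non-empty, as we assume, the trivial bound for $S(k)$ gives $V \ll N$. So it suffices to show that
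\begin{align}
\label{eGoal}
|\KK| \ll Z^{31} K^2 V^{-3}.
\end{align}
Put $G := V/Z^7$, which lies in the range (\ref{eRange}). Let $\RR$ be the set of integer multiples $\kappa$ of $G$ such that $[\kappa, \kappa + G)$ meets $\KK$. Then $\RR \subseteq [K/2, 2K]$ and $|\RR| \leq |\KK|$. We take $D(\phi) := \sum_{\kappa \in \RR} e^{i\kappa\phi}$.

Fix a Schwartz function $\Omega \geq 0$ such that $\Omega \geq 1$ on $[0, 1]$ and such that $\widehat{\Omega}(\xi) := \int_\R \Omega(u) e^{iu\xi} du$ is supported in $[-1, 1]$. Poisson summation in $k$ yields
\begin{align}
\label{ePairs}
|\KK| VN &\leq \sum_{\kappa \in \RR} \sum_{k \in \Z} \Omega\left(\frac{k - \kappa}{G}\right) |S(k)|^2 \nonumber \\
&= G \sum_{v, v'} w(|v|^2/N) \overline{w(|v'|^2/N)} \, \widehat{\Omega}(G \arg z) D(\arg z),
\end{align}
where $z = x + iy := v/v'$ and $\arg z \in (-\pi, \pi]$. Every non-zero term has $\frac{1}{4} \leq x \leq 2$ and $|y| \leq 2/G$. Put $d := \im(v\overline{v'}) = y|v'|^2$. Interchanging $v$ and $v'$ conjugates the summand, so we only need to consider $d \geq 0$. We split the terms with $d > 0$ dyadically in $y$, and write $E_Y$ for the part of the sum over $v, v'$ that carries the weight $\psi(y/Y)$. Here $Y \leq 4/G$.

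We first dispose of the terms with $d = 0$ and of those with $Y < Z^4/K$. All of them have $0 \leq d \leq 4Z^5$. Fix $d$, and write $v = av_0$ with $a \geq 1$ and $v_0$ primitive. The possible $v'$ lie in a single coset of $\Z v_0$, so there are $\ll a$ of them. There are $\ll N/a^2$ choices of $v$ for each $a$, and hence $\ll N \log K$ pairs for each $d$. Therefore these terms contribute
\[
\ll G |\RR| Z^5 N \log K \ll Z^{-1} |\KK| VN
\]
to (\ref{ePairs}), which we absorb in the left hand side. As $G \leq V$, we are left with
\begin{align}
\label{eDyadic}
|\KK| N \ll \sum_{Z^4/K \leq Y \leq 4/G} |E_Y|.
\end{align}

Our next step is to separate $d$ from $z$ in $E_Y$. Without changing the sum, we may impose the condition $d \leq W := 4NY$. We may also insert a factor $\psi_1(x)$, where $\psi_1$ is a fixed smooth function that is $1$ on $[\frac{1}{4}, 2]$ and supported in $[\frac{1}{8}, 4]$. These restrictions and the weight $\psi(y/Y)$ allow only $\ll N^2$ pairs $(v, v')$. By Mellin inversion we have for all $u > 0$
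\[
w(u) = \int_{-Z^2}^{Z^2} \tilde{w}(t) u^{it} dt + O(K^{-100}), \quad \int_\R |\tilde{w}(t)| dt \ll Z.
\]
Since $|v'|^2 = d/y$ and $|v|^2 = |z|^2 d/y$, we have
\[
(|v|^2/N)^{it} (|v'|^2/N)^{-it'} = (d/N)^{i(t - t')} |z|^{2it} y^{i(t' - t)}.
\]
For $|t|, |t'| \leq Z^2$ the function
\[
b(z) := \psi_1(x) \psi(y/Y) \widehat{\Omega}(G \arg z) |z|^{2it} y^{i(t' - t)}
\]
is an amplitude, because $GY \leq 4$. Let $F_{t, t'}$ be the Poincar\'e series of $b(z) D(\arg z)$.

We now group the pairs $(v, v')$ according to the lattice $\LL$ they span. The number $d$ is the index of $\LL$, and the sum of $b(z) D(\arg z)$ over the positively oriented bases of $\LL$ equals $2F_{t, t'}(z_\LL)$. Hence
\[
E_Y \ll Z^2 \sup_{|t|, |t'| \leq Z^2} \sum_{[\Z[i] : \LL] \leq W} |F_{t, t'}(z_\LL)| + K^{-10}.
\]
The sum is empty if $W < 1$. Otherwise we apply Lemma \ref{lPoints} with $T = KY$, noting that $W \leq 4ZT$. Together with Proposition \ref{pPoincare} this gives
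\[
E_Y \ll Z^2 \cdot NY \log K \cdot ZKY \cdot \frac{Z^{3/2} |\RR|^{1/2}}{G^{1/2} Y} \ll Z^5 NKY |\KK|^{1/2} G^{-1/2}.
\]
We sum over the powers of two $Y \leq 4/G$ in (\ref{eDyadic}) and obtain $|\KK|^{1/2} \ll Z^5 K G^{-3/2}$. This is (\ref{eGoal}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tSixth}]
It is enough to treat the range $K \leq k \leq 2K$. If $|t| > Z$, then $K \leq |t|^{1/\epsilon}$ and the convexity bound suffices. Suppose that $|t| \leq Z$. The inner sum in Lemma \ref{lAFE} is at most $N^{-1/2} |S(4k)|$ in absolute value, where $S$ is formed with the weight
\[
w(x) := \psi(x) x^{-\frac{1}{2} - c - i(t + u)}.
\]
This weight does not depend on $k$ and satisfies $w^{(j)} \ll_j Z^j$. By H\"older's inequality and Proposition \ref{pSixth}, with $4K$ in place of $K$, the sixth moment is $\ll Z^{33} K^2$. The theorem follows after renaming $\epsilon$.
\end{proof}

If we use (\ref{eSecond}) instead of Proposition \ref{pSixth}, the same proof bounds the second moment by $K^{1 + \epsilon} (1 + |t|)^B$. The Cauchy--Schwarz inequality then gives
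\begin{align}
\label{eFourth}
\sum_{1 \leq k \leq K} \left|L\left(\tfrac{1}{2} + it, \lambda^k\right)\right|^4 \ll K^{3/2 + \epsilon} (1 + |t|)^B.
\end{align}

\begin{prop}
\label{pSumI}
Let $A$ be a block of type I and length $N$. Then we have for all $\eta \geq 0$
\[
|\{1 \leq k \leq K : A^\ast(k) \geq N^{1 - \eta}\}| \ll K^{(3 + \epsilon)\eta}.
\]
\end{prop}

\begin{proof}
Let $w$ be the weight of $A$ and put $\hat{w}(s) := \int_0^\infty w(x) x^{s - 1} dx$. Since $L(s, \lambda^k)$ is entire for $k \geq 1$, we have
\[
A(k, t) = \frac{1}{2\pi} \int_\R \hat{w}\left(\tfrac{1}{2} + i(u + t)\right) N^{\frac{1}{2} + i(u + t)} L\left(\tfrac{1}{2} + iu, \lambda^k\right) du.
\]
The function $\hat{w}$ decays rapidly and $1 + |u| \leq (1 + |t|)(1 + |u + t|)$. Hence
\[
A^\ast(k) \ll N^{1/2} \int_\R \left|L\left(\tfrac{1}{2} + iu, \lambda^k\right)\right| \frac{du}{(1 + |u|)^{B_0}}.
\]
We apply H\"older's inequality, followed by (\ref{eFourth}) or Theorem \ref{tSixth} with $\epsilon/20$ in place of $\epsilon$. It follows that the number of $k$ in question is
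\[
\ll K^{\epsilon/20} \min\left(K^{3/2} N^{-2 + 4\eta}, \ K^2 N^{-3 + 6\eta}\right).
\]
The proposition is trivial for $\eta \geq \frac{1}{3}$. Recall that $N > K^{3/4}$. If $\frac{1}{20} \leq \eta \leq \frac{1}{3}$, the first term gives the bound $K^{3\eta + \epsilon/20} \leq K^{(3 + \epsilon)\eta}$. If $\eta \leq \frac{1}{20}$, the second term gives the bound $K^{\epsilon/20 - 1/40} \leq 1$.
\end{proof}

\section{Sums of type II}
\label{sSumII}
For the short blocks we only need the mean value theorem, applied to a suitable power.

\begin{prop}
\label{pSumII}
Let $A$ be a block of length $N$ with $K^\epsilon \leq N \leq K^{3/4}$. Then we have for all $\eta \geq 0$
\[
|\{1 \leq k \leq K : A^\ast(k) \geq N^{1 - \eta}\}| \ll K^{3\eta} (\log K)^B.
\]
\end{prop}

\begin{proof}
Let $m$ be the least integer with $N^m \geq K$, so that $m \leq 1 + 1/\epsilon$. We have $N^m \leq K^{3/2}$. Indeed, $m = 2$ if $N \geq K^{1/2}$, and otherwise $N^m < KN < K^{3/2}$.

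The coefficients of $A(k, t)^m$ are supported on $\Norm\nn \leq (2N)^m$ and bounded by $\tau(\nn)^m$. Differentiating in $t$ multiplies them by $i \log \Norm\nn \ll \log K$. By the Sobolev inequality on unit intervals
\[
A^\ast(k)^{2m} \ll \int_\R \left(\left|A(k, t)^m\right|^2 + \left|\partial_t \left(A(k, t)^m\right)\right|^2\right) \frac{dt}{(1 + |t|)^2}.
\]
Lemma \ref{lMean} therefore gives
\[
\sum_{1 \leq k \leq K} A^\ast(k)^{2m} \ll (K + N^m) N^m (\log K)^B \ll N^{2m} (\log K)^B.
\]
So the number of $k$ with $A^\ast(k) \geq N^{1 - \eta}$ is $\ll N^{2m\eta} (\log K)^B \leq K^{3\eta} (\log K)^B$.
\end{proof}

Proposition \ref{pSumI} and Proposition \ref{pSumII} together establish (\ref{eLarge}), which completes the proofs of Theorems \ref{tAll}, \ref{tAlmost} and \ref{tZeros}.

\begin{thebibliography}{99}
\bibitem{Chamizo} F. Chamizo. The large sieve in Riemann surfaces. \emph{Acta Arith.} 77, 1996.
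\bibitem{Coleman} M.D. Coleman. A zero-free region for the Hecke $L$-functions. \emph{Mathematika} 37, 1990.
\bibitem{Good} A. Good. The square mean of Dirichlet series associated with cusp forms. \emph{Mathematika} 29, 1982.
\bibitem{HL} G. Harman and P. Lewis. Gaussian primes in narrow sectors. \emph{Mathematika} 48, 2001.
\bibitem{HB1} D.R. Heath-Brown. The twelfth power moment of the Riemann zeta-function. \emph{Quart. J. Math. Oxford} 29, 1978.
\bibitem{HB2} D.R. Heath-Brown. Prime numbers in short intervals and a generalized Vaughan identity. \emph{Canad. J. Math.} 34, 1982.
\bibitem{Hecke} E. Hecke. Eine neue Art von Zetafunktionen und ihre Beziehungen zur Verteilung der Primzahlen II. \emph{Math. Z.} 6, 1920.
\bibitem{HLR} B. Huang, J. Liu and Z. Rudnick. Gaussian primes in almost all narrow sectors. \emph{Acta Arith.} 193, 2020.
\bibitem{Iwaniec1} H. Iwaniec. Fourier coefficients of cusp forms and the Riemann zeta-function. \emph{S\'em. Th\'eor. Nombres Bordeaux}, 1979/80.
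\bibitem{Iwaniec2} H. Iwaniec. \emph{Spectral methods of automorphic forms}. Second edition, Amer. Math. Soc., 2002.
\bibitem{IK} H. Iwaniec and E. Kowalski. \emph{Analytic number theory}. Amer. Math. Soc., 2004.
\bibitem{JT} O. J\"arviniemi and J. Ter\"av\"ainen. Gaussian almost primes in almost all narrow sectors. \emph{Rev. Mat. Iberoam.} 40, 2024. arXiv:2303.05822.
\bibitem{Jutila1} M. Jutila. \emph{Lectures on a method in the theory of exponential sums}. Tata Institute of Fundamental Research, 1987.
\bibitem{Jutila2} M. Jutila. On spectral large sieve inequalities. \emph{Funct. Approx. Comment. Math.} 28, 2000.
\bibitem{Montgomery} H.L. Montgomery. \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}. Amer. Math. Soc., 1994.
\bibitem{PS} O. Parzanchevski and P. Sarnak. Super-golden-gates for $PU(2)$. \emph{Adv. Math.} 327, 2018.
\bibitem{Reznikov} A. Reznikov. Rankin--Selberg without unfolding and bounds for spherical Fourier coefficients of Maass forms. \emph{J. Amer. Math. Soc.} 21, 2008.
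\bibitem{Ricci} S.J. Ricci. \emph{Local distribution of primes}. PhD thesis, University of Michigan, 1976.
\bibitem{RW} Z. Rudnick and E. Waxman. Angles of Gaussian primes. \emph{Israel J. Math.} 232, 2019.
\bibitem{Sohne} P. S\"ohne. On an upper bound for Hecke zeta-functions with Gr\"ossencharacters. \emph{J. Number Theory} 66, 1997.
\end{thebibliography}

\end{document}
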